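\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\G{{\mathbb G}}
\def\hh{{\mathbb H}}
\def\loc{{\rm loc}}
\def\ez{\epsilon}
\def\avint{\mathop{{\int\mkern-17mu-}}\nolimits}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[$HW^{2,q}_\loc$-regularity in Carnot groups]
{$HW^{2,q}_\loc$-regularity for $p$-harmonic functions in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a Carnot group of rank $m$ and step $s$, and suppose that $s\le2$, or $p\le4$, or $p>m$.
We prove that all $p$-harmonic functions in $\G$ belong to $HW^{2,q}_\loc$ if and only if all
$p$-harmonic functions in $\rr^m$ belong to $W^{2,q}_\loc$. In every group of rank two, including the
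Heisenberg group $\hh^1$, this determines the admissible $q<\infty$ for all $1<p<\infty$.
In every group of rank $m\ge3$, whatever its step, it gives the $HW^{2,2}_\loc$-regularity for $1<p<3+\frac2{m-2}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be a Carnot group of rank $m\ge2$ and step $s$, and let $X_1,\dots,X_m$ be a basis of its
left invariant horizontal vector fields. Given $1<p<\infty$ and a domain $\Omega\subset\G$, we say that
$u\in HW^{1,p}_\loc(\Omega)$ is $p$-harmonic if
\begin{equation}\label{plap}
\sum_{i=1}^mX_i(|Xu|^{p-2}X_iu)=0\quad\mbox{in }\Omega
\end{equation}
in the sense of distributions, where $Xu=(X_1u,\dots,X_mu)$. We write $u\in HW^{2,q}_\loc(\Omega)$
when $u$, $Xu$ and $XXu=(X_iX_ju)_{m\times m}$ all lie in $L^q_\loc(\Omega)$.
The case $s=1$ is $\rr^m$, and the Heisenberg group $\hh^n$ has $m=2n$ and $s=2$.

For $p=2$ solutions are smooth by H\"ormander's theorem \cite{ho}, and for every $p$ they are H\"older
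continuous \cite{cdg}. The boundedness and H\"older continuity of $Xu$ for all $p$ are due to Zhong
\cite{zh} and Mukherjee and Zhong \cite{mz} in $\hh^n$, and to Citti and Mukherjee \cite{cm} in step two.
In higher step, the published results known to us concern nondegenerate equations \cite{c99,dm2} or
$p$ close to $2$ \cite{d08}.

Second order derivatives are less understood. In $\rr^2$ their optimal integrability was found by
Iwaniec and Manfredi \cite{im}. In $\rr^m$, $m\ge3$, the $W^{2,2}_\loc$-regularity holds for
$1<p<3+\frac2{m-2}$; see Manfredi and Weitsman \cite{mw} and also \cite{dpzz}.
In $\hh^n$, extending the work of Domokos and Manfredi \cite{dm1} and Zhong \cite{zh}, Liu, Peng and Zhou \cite{lpz} obtained the
$HW^{2,2}_\loc$-regularity for
$$1<p\le4\ \mbox{ if }n=1,\qquad 1<p<3+\frac1{n-1}\ \mbox{ if }n\ge2.$$
They asked whether $\hh^1$ behaves like $\rr^2$ for all $p$, and noted that for $n\ge2$ the remaining
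range is open both in $\hh^n$ and in $\rr^{2n}$. Behind both remarks lies the question whether
non-commutativity costs any second order regularity at all.

Our aim is to show that it does not, provided that
\begin{equation}\label{range}
s\le2,\qquad\mbox{or}\qquad p\le4,\qquad\mbox{or}\qquad p>m.
\end{equation}
This is no restriction on $p$ in Heisenberg groups, nor in any group of rank at most four.

\begin{thm}\label{thm1}
Assume \eqref{range} and let $1\le q<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] Every $p$-harmonic function in a domain of $\rr^m$ belongs to $W^{2,q}_\loc$.
\item[(ii)] Every $p$-harmonic function in a domain of $\G$ belongs to $HW^{2,q}_\loc$.
\item[(iii)] There are $q_1>q$ and $C$ such that every $p$-harmonic function $u$ in a domain
$\Omega\subset\G$ belongs to $HW^{2,q_1}_\loc(\Omega)$ and satisfies
\begin{equation}\label{main}
\Big(\avint_{B_r(x)}|XXu|^{q_1}\Big)^{1/q_1}\le\frac Cr\avint_{B_{2r}(x)}|Xu|
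\qquad\forall B_{2r}(x)\Subset\Omega.
\end{equation}
\end{enumerate}
\end{thm}

In rank two this settles the problem. For $p>2$ put
$$\alpha_p=\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}\in\Big(\frac13,1\Big),\qquad q_p=\frac2{1-\alpha_p}>3,$$
and put $q_p=\infty$ for $1<p\le2$.

\begin{cor}\label{cor1}
Let $\G$ have rank two and any step, and let $1<p<\infty$ and $1\le q<\infty$.
All $p$-harmonic functions in domains of $\G$ belong to $HW^{2,q}_\loc$ if and only if $q<q_p$.
In particular they belong to $HW^{2,3}_\loc$ for every $p$.
\end{cor}

\begin{cor}\label{cor2}
Let $\G$ have rank $m\ge3$ and any step, and let $1<p<3+\frac2{m-2}$.
Then there is $q>2$ such that all $p$-harmonic functions in domains of $\G$ belong to $HW^{2,q}_\loc$.
\end{cor}

\begin{rem}\rm
(i) By Theorem \ref{thm1}, the two open problems of \cite[Remark 1.2 (ii)]{lpz}, in $\hh^n$ and in
$\rr^{2n}$, are one and the same. We do not solve the Euclidean problem. Nor do we know whether
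Theorem \ref{thm1} holds when $s\ge3$ and $4<p\le m$.

(ii) Further Euclidean results carry over at once. The preprint of Kim \cite{kim} adds the endpoint
$p=3+\frac2{m-2}$ to Corollary \ref{cor2}. That of Behn, Diening and Nowak \cite{bdn} gives all
$q<\infty$ in rank three for $\frac43\le p\le2$. An unrefereed manuscript of Jin, cited in \cite{kim},
states a second order estimate in $\rr^3$ for all $p$. None of these is used below.

(iii) The proof requires the H\"older continuity of $Xu$. We therefore prove it, in all Carnot groups
and for all $p$, in Proposition \ref{c1a}.
\end{rem}

We now outline the proof. Its core is the following Liouville theorem. Let $\pi:\G\to\rr^m$ be the
projection onto the first layer, and say that $u$ has growth $b$ if $\sup_{B_R}|u|=O(R^b)$ as $R\to\infty$.

\begin{thm}\label{liou}
Assume \eqref{range}. If $u$ is $p$-harmonic in $\G$ and has growth $b<2$, then $u=v\circ\pi$ with $v$
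$p$-harmonic in $\rr^m$.
\end{thm}

The bound $b<2$ is sharp when $s\ge2$, since the exponential coordinates of the second layer are $p$-harmonic.

To prove Theorem \ref{liou} we study $w(x)=u(zx)-u(x)$ for small $z\in\ker\pi$. Such differences were
estimated in integral norms by Capogna \cite{c99} and Domokos \cite{d04}; we estimate them pointwise.
As the sum of $w$ along $x,xz,xz^2,\dots$ essentially telescopes, the upper level sets of $w$ are thin and support a Poincar\'e
inequality with a very small constant. With the Caccioppoli inequality, this forces them to be empty.
In Section 3 we get in this way the H\"older continuity of $Xu$, and Theorem \ref{liou} for $p\le4$.
For $p>4$ the Poincar\'e inequality must carry the weight $|Xu|^{p-2}$. Section 4 controls the
derivative of this weight, starting from a divergence identity like those in \cite{dpzz,lpz,sa}.

Theorem \ref{thm1} then follows by an induction on scales. Near a critical point, either $|Xu|$
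vanishes more slowly than linearly, and then $u$ looks Euclidean by Theorem \ref{liou}, or it vanishes at
least almost linearly, and then $XXu$ is almost bounded. The use of a regularity scale is in the spirit of \cite{cn}.

\section{Preliminaries}

Let $V_1\oplus\dots\oplus V_s$ be the Lie algebra of $\G$, $\delta_r$ the dilations, $0$ the identity, $d$ the
Carnot--Carath\'eodory distance and $\|x\|=d(0,x)$. Balls, H\"older norms and Lipschitz functions refer to $d$.
We write $B_r=B_r(0)$; the Haar measure satisfies $|B_r(x)|=r^Q|B_1|$. We use freely the Sobolev and Poincar\'e
inequalities on balls, the compact embedding and the maximal theorem; see \cite{hk}.
Constants $C,c>0$ may depend on $\G$, $p$ and on parameters already fixed, but not on the solution or the scale.
Throughout,
$$g=|Xu|,\qquad g_r(x)=\sup_{B_r(x)}g.$$

Set $\G_j=\exp(V_j\oplus\dots\oplus V_s)$ and $\G_{s+1}=\{0\}$, so that $\G_2=\ker\pi$. Then
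\begin{equation}\label{alg}
z^{-1}x^{-1}zx\in\G_{j+1}\quad(z\in\G_j,\ x\in\G),\qquad
\|z^N\|\le CN^{1/2}\|z\|\quad(z\in\G_2,\ N\ge1).
\end{equation}
For $j\ge2$, $\G/\G_j$ is a Carnot group of rank $m$. The quotient map intertwines the horizontal fields
and maps balls onto balls of the same radius. Hence a function on the quotient is $p$-harmonic if and only if its lift is.

The next lemma collects standard consequences of \cite{cdg} and the Poincar\'e inequality.

\begin{lem}\label{basic}
There is $\beta_0\in(0,1)$ such that, if $u$ is $p$-harmonic in $B_{2r}$ and $0<t\le r$, then
$$\osc_{B_t}u\le C\Big(\frac tr\Big)^{\beta_0}\osc_{B_r}u,\qquad
\Big(\avint_{B_{r/2}}g^p\Big)^{1/p}\le\frac Cr\osc_{B_r}u\le C\avint_{B_{2r}}g.$$
A locally bounded sequence of $p$-harmonic functions has a subsequence converging locally uniformly to a $p$-harmonic function.
\end{lem}

We say that $H(j,b)$ holds if there is $C$ such that
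$$|u(z)-u(0)|\le C\|z\|^b\osc_{B_1}u\quad\mbox{for all $z\in\G_j\cap B_1$ and all $p$-harmonic $u$ in $B_1$.}$$
Thus $H(1,\beta_0)$ holds. By dilation, to verify $H(j,b)$ it suffices to consider small $z$ and solutions in
$B_4$ with oscillation at most $1$. Conversely, $H(j,b)$ gives
\begin{equation}\label{scaled}
|u(xz)-u(x)|\le C(\|z\|/R)^b\osc_{B_R(x)}u\qquad\forall z\in\G_j\cap B_R
\end{equation}
for solutions in $B_R(x)$. In particular entire solutions of growth less than $b$ are then constant on the cosets of $\G_j$.

\begin{lem}\label{thin}
Let $z\in\G$ and let $N\ge1$ be an integer.

{\rm(i)} Let $t\ge1$, and let $f\in HW^{1,t}(\G)$ be continuous with compact support. If for every $x$ one of the numbers
$f(xz^i)$, $0\le i<N$, is zero, then $\|f\|_{L^t}\le N\|z\|\,\|Xf\|_{L^t}$.

{\rm(ii)} Assume $H(j,b)$ with $j\ge2$, $z\in\G_j$ and $N\|z\|<1$. If $u$ is $p$-harmonic in $B_4$ and $x\in B_3$, then
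$$\frac1N\sum_{i=0}^{N-1}[u(xz^{i+1})-u(xz^i)]\le CN^{b/2-1}\|z\|^b\osc_{B_4}u.$$
\end{lem}

\begin{proof}
In (i) we have $|f(x)|\le\sum_{i<N}|f(xz^{i+1})-f(xz^i)|$. Integrating along a geodesic from $0$ to $z$ and using the
right invariance of the measure, we see that each term has $L^t$-norm at most $\|z\|\,\|Xf\|_{L^t}$.
In (ii) the sum equals $u(xz^N)-u(x)$, and we apply \eqref{scaled} and \eqref{alg}.
\end{proof}

Write $\mathcal A(\xi)=|\xi|^{p-2}\xi$, $\Phi(\sigma,t)=(\sigma+t)^{p-2}t^2$ and $\bar p=\max\{p,2\}$. Recall that
\begin{equation}\label{mono}
c\,\Phi(|\xi|,|\zeta|)\le\langle\mathcal A(\xi+\zeta)-\mathcal A(\xi),\zeta\rangle
\le|\mathcal A(\xi+\zeta)-\mathcal A(\xi)||\zeta|\le C\Phi(|\xi|,|\zeta|).
\end{equation}
Moreover $\Phi(\sigma,t)/t$ increases with $t$, and $\Phi(\sigma,Kt)\le K^{\bar p}\Phi(\sigma,t)$ for $K\ge1$.

\begin{lem}\label{cacc}
Let $u$ and $u+w$ be $p$-harmonic in $\Omega$, and let $f=(w-k)_+$ with $k\in\rr$. If $0\le\eta\le1$ is Lipschitz with compact
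support in $\Omega$, and $f|X\eta|\le S$ for a constant $S>0$, then
$$\int\Phi(g,|Xf|)\eta^{\bar p}\le C\int_{\{f\eta>0\}}\Phi(g,S).$$
\end{lem}

\begin{proof}
Test the difference of the equations with $f\eta^{\bar p}$. By \eqref{mono}, for some $C_0\ge1$,
$$\int\Phi(g,|Xf|)\eta^{\bar p}\le C_0\int_{\{f\eta>0\}}\frac{\Phi(g,|Xf|)}{|Xf|}\,\eta^{\bar p-1}S.$$
The part where $\eta|Xf|\ge2C_0S$ is absorbed on the left. Elsewhere the integrand is at most
$\Phi(g,2C_0S/\eta)\eta^{\bar p}\le C\Phi(g,S)$.
\end{proof}

We shall use this twice in the following form. Given $h,R>0$ and an integer $J$, put
\begin{equation}\label{levels}
k_l=\Big(1+\frac lJ\Big)h,\quad R_l=\Big(1-\frac l{2J}\Big)R,\quad E_l=\{w>k_l\}\cap B_{R_l}\qquad(0\le l\le J).
\end{equation}
For $l<J$ let $\chi_l=(w-k_l)_+\eta_l$, where the cut-off $\eta_l$ is supported in $B_{R_l}$, equals $1$ on $B_{R_{l+1}}$
and satisfies $|X\eta_l|\le4J/R$. If $S\ge4JR^{-1}\sup_{B_R}|w|$, then
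\begin{equation}\label{level}
\begin{gathered}
\int_{E_{l+1}}\Phi(g,|Xw|)\le C\int_{E_l}\Phi(g,S),\\
|X\chi_l|\le(|Xw|+S)1_{E_l},\qquad \chi_l\ge h/J\ \mbox{ on }E_{l+1}.
\end{gathered}
\end{equation}

\section{A pointwise upper bound for $Xu$ and its oscillation}

This section does not use \eqref{range}. Its main result is the following.

\begin{prop}\label{c1a}
There is $\alpha\in(0,1)$ such that $H(2,1+\alpha)$ holds and every $p$-harmonic function $u$ in $B_{2r}(x)$ satisfies
\begin{equation}\label{holder}
\sup_{B_r(x)}|Xu|+r^\alpha[Xu]_{C^{0,\alpha}(B_r(x))}\le C\avint_{B_{2r}(x)}|Xu|.
\end{equation}
\end{prop}

We first show that solutions are more regular along the last layer than in general. Put
$$\vartheta=\min\Big\{\frac12,\frac2p\Big\},\qquad\kappa=\frac1{1-\vartheta}\in(1,2].$$

\begin{lem}\label{center}
If $s\ge2$ and $H(1,\beta)$ holds with $0<\beta\le1$, then $H(s,b)$ holds for all $b<\kappa\beta$.
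\end{lem}

\begin{proof}
Fix $\bar b\in(\beta,\kappa\beta)$. It suffices to find $\ez>0$ such that $H(s,b)$ implies $H(s,b+\ez)$
whenever $\beta\le b\le\bar b$. Let $u$ be $p$-harmonic in $B_4$ with oscillation at most $1$, and let
$z\in\G_s$ with $r=\|z\|$ small. As $z$ is central,
$$w(x):=u(zx)-u(x)=u(xz)-u(x),$$
so $u+w$ is $p$-harmonic and $|w|\le Cr^b$ in $B_3$. Use \eqref{levels} with $R=1$, $h=r^{b+\ez}$, $S=Cr^b$
and $J$ a multiple of $3$, and let $N=\lceil r^{-4\ez/(2-\bar b)}\rceil$.
By Lemma \ref{thin} (ii), for each $x\in B_1$ there is $i<N$ with $w(xz^i)\le Cr^{b+2\ez}\le h$.
So Lemma \ref{thin} (i) applies to every $\chi_l$, and \eqref{level} gives
\begin{equation}\label{e3.1}
h|E_{l+3}|\le CNr\int_{E_{l+2}}(|Xw|+S).
\end{equation}

Let $\varrho=ch^{1/\beta}$ and $\Lambda=h^{1-1/\beta}\ge1\ge S$. By $H(1,\beta)$, if $c=c(J)$ is small, the
$\varrho$-neighbourhood of $E_{l+1}$ lies in $E_l$. By $H(1,\beta)$ and Lemma \ref{basic}, the mean of $g^p$ on
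$B_\varrho(x)$, $x\in B_1$, is at most $C\Lambda^p$. Covering $E_{l+1}$ by such balls with bounded overlap, we get
$$\int_{E_{l+1}}g^p\le C\Lambda^p|E_l|.$$
If $p\ge2$, then \eqref{level} yields $\int_{E_{l+2}}|Xw|^p\le C\Lambda^{p-2}S^2|E_l|$.
If $p<2$, it yields $\int_{E_{l+2}}\Phi(g,|Xw|)\le CS^p|E_l|$, and we use
$t\le C\Phi(g,t)^{1/p}+Cg^{1-p/2}\Phi(g,t)^{1/2}$. In both cases H\"older's inequality leads to
$$\int_{E_{l+2}}(|Xw|+S)\le C\Lambda(S/\Lambda)^{\min\{2/p,\,p/2\}}|E_l|\le C\Lambda^{1-\vartheta}S^\vartheta|E_l|.$$
Inserting this in \eqref{e3.1}, we obtain
$$|E_{l+3}|\le Cr^{1-b/(\kappa\beta)-O(\ez)}|E_l|\le Cr^{c_0}|E_l|,\qquad c_0=\frac12\Big(1-\frac{\bar b}{\kappa\beta}\Big),$$
for a small $\ez$ independent of $b$ and $J$. Thus $|E_J|\le Cr^{c_0J/3}$.

If $w(0)>3h$, then $B_\varrho\subset E_J$ and $|E_J|\ge cr^{3Q/\beta}$. With $J>9Q/(c_0\beta)$ this is impossible for
small $r$. Hence $u(z)-u(0)\le3r^{b+\ez}$, and the same holds for $-u$.
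\end{proof}

\begin{cor}\label{liou0}
If $H(1,\beta)$ holds with $0<\beta\le1$, then every $p$-harmonic function in $\G$ of growth $b<\kappa\beta$
equals $v\circ\pi$ with $v$ $p$-harmonic in $\rr^m$.
\end{cor}

\begin{proof}
If $s\ge2$, the function descends to $\G/\G_s$ by Lemma \ref{center} and \eqref{scaled}. Lifting shows that
$H(1,\beta)$ holds in $\G/\G_s$, so we conclude by induction on $s$.
\end{proof}

We also need compactness near affine functions of large slope.

\begin{lem}\label{linear}
Let $v_i$ be locally uniformly bounded functions on balls exhausting $\G$. Suppose that $v_i+\langle\xi_i,\pi\rangle$ is $p$-harmonic,
$|\xi_i|\to\infty$ and $\xi_i/|\xi_i|\to e$. Then a subsequence converges locally uniformly to a smooth solution $v$ of
$\sum a_{jk}X_jX_kv=0$, where $(a_{jk})=I+(p-2)e\otimes e$.
\end{lem}

\begin{proof}
We work in a fixed ball $B$ and apply Lemma \ref{cacc} with $u=\langle\xi_i,\pi\rangle$ and $w=v_i$, so that $g=|\xi_i|$ is constant.
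Taking $k$ below $\inf v_i$ gives
$$\int_B(1+|Xv_i|/|\xi_i|)^{p-2}|Xv_i|^2\le C.$$
Along a subsequence, $v_i\to v$ in $L^1(B)$ and $Xv_i\to Xv$ weakly in $L^{\min\{p,2\}}(B)$.
The maps $\mathcal A_i(\zeta)=|\xi_i|^{2-p}[\mathcal A(\xi_i+\zeta)-\mathcal A(\xi_i)]$ converge locally uniformly to
the linear map $(a_{jk})$, and $\int_{B\cap\{|Xv_i|>M\}}|\mathcal A_i(Xv_i)|\le C/M$ by \eqref{mono}.
So $v$ solves the linear equation, and it is smooth by \cite{ho}.

Since $t\le S+S\Phi(g,t)/\Phi(g,S)$, Lemma \ref{cacc} also gives $\int_{\{\eta=1\}}|Xf|\le CS|\{f\eta>0\}|$ for $f=(v_i-k)_+$.
By the $L^1$-Sobolev inequality, for levels $k<k'$ in a bounded range and balls $B_t(x)\subset B_T(x)\subset B$,
$$(k'-k)\,|\{v_i>k'\}\cap B_t(x)|^{1-1/Q}\le\frac C{T-t}\,|\{v_i>k\}\cap B_T(x)|.$$
If $k>\sup_{B_T(x)}v$, the right hand side tends to $0$. De Giorgi's iteration then gives
$\limsup_i\sup_{B_{T/2}(x)}v_i\le k$. The same applies to $-v_i$. As $v$ is continuous, the convergence is locally uniform.
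\end{proof}

Proposition \ref{c1a} now follows by a blow-up argument of the kind used by Simon \cite{si}.

\begin{proof}[Proof of Proposition \ref{c1a}]
In $\rr^m$, \eqref{holder} holds with some exponent $\alpha_0\in(0,1)$; see \cite{db}. Hence $p$-harmonic functions in $\rr^m$ of
growth less than $1+\alpha_0$ are affine.

Assume $H(1,\beta)$ with $\beta\le1$, and let $0<b<\min\{\kappa\beta,1+\alpha_0\}$, $b\ne1$. Let $\mathcal P$ consist of the constants if
$b<1$, and of the functions $c+\langle\xi,\pi\rangle$ if $b>1$. Put $e(u,r)=\inf_{P\in\mathcal P}\sup_{B_r}|u-P|$.
We claim that $p$-harmonic functions in $B_1$ satisfy
\begin{equation}\label{decay}
e(u,r)\le Cr^b\osc_{B_1}u\qquad(0<r\le1).
\end{equation}
Otherwise there are solutions $u_i$ of oscillation $1$ and radii $r_i$ with
$$r_i^{-b}e(u_i,r_i)\ge\max\Big\{i,\ \frac12\sup_{r_i\le t\le1}t^{-b}e(u_i,t)\Big\}.$$
Then $r_i\to0$. Let $P_i$ realize $e(u_i,r_i)$ and set $v_i=(u_i-P_i)\circ\delta_{r_i}/e(u_i,r_i)$. We have
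$e(v_i,1)=\sup_{B_1}|v_i|=1$ and $e(v_i,t)\le2t^b$ for $1\le t\le1/r_i$. Comparing best approximations on dyadic balls gives
$\sup_{B_t}|v_i|\le Ct^b$ for these $t$. Moreover $v_i+\langle\xi_i,\pi\rangle$ is $p$-harmonic for some $\xi_i$, with $\xi_i=0$ if $b<1$.

Pass to a subsequence. If $\xi_i\to\xi$, then $v_i\to v$ locally uniformly by Lemma \ref{basic}, and
$v+\langle\xi,\pi\rangle$ is $p$-harmonic of growth $b$. Corollary \ref{liou0} and the choice of $b$ give $v\in\mathcal P$.
If $|\xi_i|\to\infty$, take the limit $v$ from Lemma \ref{linear}. The interior estimate
$|XXv(x)|\le CR^{-2}\sup_{B_R(x)}|v|$ gives $XXv=0$, and again $v\in\mathcal P$.
Both cases contradict $e(v,1)=1$, which proves \eqref{decay}.

For $b<1$, \eqref{decay} gives $H(1,b)$. Starting from $\beta_0$ and using $\kappa>1$, we reach $H(1,\beta)$ for every $\beta<1$.
So \eqref{decay} holds for some $b=1+\alpha>1$. Apply it at each $x\in B_{1/2}$. The best approximations on dyadic balls around $x$
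converge to some $P_x\in\mathcal P$ with
$$|XP_x|\le C\osc_{B_1}u,\qquad|u(y)-P_x(y)|\le Cd(x,y)^{1+\alpha}\osc_{B_1}u\quad(y\in B_1).$$
Thus $Xu(x)=XP_x$. Comparing $P_x$ and $P_y$ on a ball of radius comparable to $d(x,y)$ gives
$|Xu(x)-Xu(y)|\le Cd(x,y)^\alpha\osc_{B_1}u$. Now \eqref{holder} follows from Lemma \ref{basic} by scaling and covering.
Since $P_0$ is constant on $\G_2$, we also have $H(2,1+\alpha)$.
\end{proof}

Call a ball $B$ \emph{regular} if ${\rm diam}\,Xu(B)<\frac12\inf_Bg$. This property passes to smaller balls, and it holds if
$|Xu-\xi|\le|\xi|/6$ in $B$ for some $\xi\ne0$. For $u$ $p$-harmonic in $B_4$ and $x\in B_3$ define
$$\rho(x)=\sup\{r\in(0,1]:B_r(x)\mbox{ is regular}\},\qquad\sup\emptyset=0.$$
The function $\rho$ is $1$-Lipschitz and vanishes exactly where $g$ does. By \eqref{holder},
\begin{equation}\label{rho}
\rho\ge cg^{1/\alpha}\mbox{ in }B_3\qquad\mbox{if }g\le1\mbox{ in }B_4.
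\end{equation}

\begin{lem}\label{smooth}
If $g(x)>0$, then $u$ is smooth in $B_{\rho(x)}(x)$ and, for each $k\ge1$,
$$|X_{i_1}\cdots X_{i_k}u|\le C_k\,g(x)\rho(x)^{1-k}\quad\mbox{in }B_{\rho(x)/2}(x).$$
\end{lem}

\begin{proof}
Smoothness in the nondegenerate case is known \cite{c99,dm2}; we recall why the bounds are uniform. After rescaling,
$|Xu-e|\le\frac12$ in $B_1$ with $|e|=1$, and $Xu$ is bounded in $C^{0,\alpha}_\loc(B_1)$ by \eqref{holder}.
For uniformly elliptic equations $\sum_iX_i(\sum_ja_{ij}X_jw+F_i)=0$ with $C^{0,\alpha}$ coefficients one has the interior
Schauder estimate $\|Xw\|_{C^{0,\alpha}}\le C(\|w\|_{L^\infty}+\|F\|_{C^{0,\alpha}})$; see \cite{xz}.
It applies with $F=0$ to the differences $u(\exp(tY)x)-u(x)$. A bound for $Xw$ implies a Euclidean H\"older bound of order $1/s$.
So finitely many iterations of fractional difference quotients bound $\widetilde Yu$ and $X\widetilde Yu$ in $C^{0,\alpha}_\loc$, for every right
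invariant field $\widetilde Y$. These fields commute with the $X_i$. Differentiating \eqref{plap} along them and repeating the argument, with $F$
made of terms already controlled, bounds all derivatives.
\end{proof}

\section{An integral upper bound for $|Xu|^{p-4}|XXu|^2$}

Throughout this section $p>4$, either $p>m$ or $s=2$, and $u$ is $p$-harmonic in $B_4$ with $g\le1$.
Put $\gamma=p-2$ if $p>m$, and $\gamma=p$ otherwise. In both cases
\begin{equation}\label{gamma}
\gamma>\frac{(p-1)(m-2)}{m-1}.
\end{equation}
We shall prove the following.

\begin{lem}\label{hardy}
Let $0<\tau<a<1$ and assume $H(2,1+a)$. There are $C$ and $\ell_0>0$ such that, for $0<\ell<\ell_0$,
$\lambda=\ell^{a-\tau}$ and every Lipschitz $\chi$ supported in $B_1$,
$$\int_{\{g>\lambda\}}g^{p-4}|XXu|^2\chi^2\le C\lambda^{p-2-\gamma}\int g^{p-2}|X\chi|^2+C\ell^{-2}\int g^{p-2}\chi^2.$$
\end{lem}

Two auxiliary results are needed. Write $T_{ij}=[X_i,X_j]$, $Tu=(T_{ij}u)_{m\times m}$ and, where $g>0$,
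$$\Theta=g^{-2}|Tu|^2+g^{-1}\sum_{i,j}\big|[T_{ij},X_i]u\big|.$$

\begin{lem}\label{bochner}
Let $\lambda,K>0$ and $W=g^\gamma(\frac g{g+\lambda})^K$. For every Lipschitz $\chi$ with compact support in $\{g>0\}$,
\begin{equation}\label{boch}
\int Wg^{-2}|XXu|^2\chi^2\le C\int W\big(|X\chi|^2+\Theta\chi^2\big),
\end{equation}
with $C$ independent of $\lambda$.
\end{lem}

\begin{proof}
We have $XXu=D_0^2u+\frac12Tu$, where $D_0^2u$ is symmetric with trace $\Delta_0u$. Set
$$F_i=\sum_jX_ju\,(X_iX_ju-2T_{ij}u)-\Delta_0u\,X_iu.$$
Since $X_iX_iX_j-X_jX_iX_i=X_iT_{ij}+T_{ij}X_i$,
$$\sum_iX_iF_i=|D_0^2u|^2-(\Delta_0u)^2-\frac34|Tu|^2+\sum_{i,j}X_ju\,[T_{ij},X_i]u.$$
Let $\nu=Xu/g$, $\sigma=\langle D_0^2u\,\nu,\nu\rangle$ and $\gamma'=\gamma+\frac{K\lambda}{g+\lambda}\in[\gamma,\gamma+K]$.
Then $XW=\gamma'Wg^{-1}XXu\,\nu$, and so
\begin{equation}\label{div}
\sum_iX_i(Wg^{-2}F_i)\ge Wg^{-2}\big(\mathcal Q-C|D_0^2u||Tu|-Cg^2\Theta\big),
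\end{equation}
where
$$\mathcal Q=|D_0^2u|^2-(\Delta_0u)^2+(\gamma'-2)\big(|D_0^2u\,\nu|^2-\sigma\Delta_0u\big).$$
Let $A$ be the block of $D_0^2u$ on $\nu^\perp$ and let $\zeta=D_0^2u\,\nu-\sigma\nu$. Equation \eqref{plap} says that
$\Delta_0u=-(p-2)\sigma$, that is, ${\rm tr}A=-(p-1)\sigma$. Hence
$$\mathcal Q=|A|^2+\gamma'|\zeta|^2+(p-1)(\gamma'-p+1)\sigma^2,\qquad|A|^2\ge\frac{(p-1)^2}{m-1}\sigma^2.$$
By \eqref{gamma}, $\mathcal Q\ge c|D_0^2u|^2$. Multiply \eqref{div} by $\chi^2$, integrate by parts, and use $|F|\le Cg|XXu|$ and
Young's inequality.
\end{proof}

The second result is a growth argument of the type introduced by Domar \cite{do}.

\begin{lem}\label{domar}
Let $\mu>0$ and let $\ell$ be small, depending on $\mu$. If $x\in B_1$, $\xi=Xu(x)$, $|\xi|\ge\ell$ and $\rho(x)<t\le1$, then
$B_{2t}(x)$ contains a ball of radius $\ell^\mu t$ on which $|Xu-\xi|\ge|\xi|/12$.
\end{lem}

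\begin{proof}
Fix an integer $J>1/(\alpha\mu)$, and let $M_i$ be the supremum of $|Xu-\xi|$ on $B_{t+it/J}(x)$, $0\le i\le J$.
As $B_t(x)$ is not regular, $M_i\ge M_0>|\xi|/6$. Suppose that the conclusion fails. Then every $y\in B_{t+it/J}(x)$, $i<J$, lies within
distance $\ell^\mu t$ of a point where $|Xu-\xi|<M_i/2$. Since $g\le7M_{i+1}$ in $B_{t/J}(y)$, \eqref{holder} gives
$M_i\le\frac12M_i+C(J\ell^\mu)^\alpha M_{i+1}$. As $M_J\le2$, we get $\ell/6\le M_0\le C(J)\ell^{\alpha\mu J}$, which is false for small $\ell$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hardy}]
Put $\lambda'=\ell^{a-\tau/2}\in(\ell,\lambda)$ and split $B_1\cap\{g>0\}$ into
$$\Omega_1=\{g\le\lambda'\},\qquad\Omega_2=\{g>\lambda',\ \rho\ge\ell\},\qquad\Omega_3=\{g>\lambda',\ \rho<\ell\}.$$
By Lemma \ref{smooth}, $\Theta+g^{-2}|XXu|^2\le C\rho^{-2}$. In $\Omega_1$ we have $g/\lambda\le g^{\tau/(2a-\tau)}$.
By \eqref{rho} we can thus fix $K$, depending only on $a,\tau,\alpha$, such that
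\begin{equation}\label{o1}
W\rho^{-2}\le Cg^\gamma\le C\lambda^{\gamma-p+2}g^{p-2}\quad\mbox{in }\Omega_1.
\end{equation}
In particular the integrals
$$I=\int_{\{g>0\}}Wg^{-2}|XXu|^2\chi^2,\qquad D=\int W|X\chi|^2$$
are finite. Apply \eqref{boch} to $\chi\min\{1,(g/\ez-1)_+\}$. The term coming from the derivative of the second factor is $O(\ez^\gamma)$ by
\eqref{o1}. Letting $\ez\to0$ we get
\begin{equation}\label{e4.1}
I\le CD+C\int_{\Omega_1\cup\Omega_2\cup\Omega_3}W\Theta\chi^2.
\end{equation}

Let $x\in\Omega_2\cup\Omega_3$ and $t=\min\{\rho(x),\ell\}$, and fix $Y\in V_j$ with $j\in\{2,3\}$. On a fixed interval around $0$, the function
$\sigma\mapsto t^{-1}[u(x\exp(\sigma t^jY))-u(x)]$ is bounded by $Ct^a$ because of $H(2,1+a)$. Its derivative of order $k$ is bounded by $C_k$
because of Lemma \ref{smooth}. The Landau--Kolmogorov interpolation inequality, with $k$ large, gives
$$|Yu(x)|\le Ct^{a-\tau/4}\,t^{1-j}\le C\ell^{\tau/4}\lambda'\,t^{1-j}.$$
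In $\Omega_2$ it follows that $\Theta\le C\ell^{-2}$, and also that $g^2\Theta=|Tu|^2\le C\lambda^2\ell^{-2}$ when $s=2$. For either value of $\gamma$ we therefore have
\begin{equation}\label{o2}
W\Theta\le C\lambda^{\gamma-p+2}\ell^{-2}g^{p-2}\ \mbox{ in }\Omega_1\cup\Omega_2,\qquad
\Theta\le C\ell^{\tau/4}\rho^{-2}\ \mbox{ in }\Omega_3.
\end{equation}

Now let $x\in\Omega_3$ and $\xi=Xu(x)$, and take the dyadic number $t$ with $t/2\le\rho(x)<t$. Set $f=\chi\,\psi(|Xu-\xi|/|\xi|)$, where $\psi$ is
Lipschitz, $\psi=1$ on $[0,\frac1{24}]$ and $\psi=0$ on $[\frac1{12},\infty)$. By Lemma \ref{domar} with $\mu=\tau/(8Q)$, $f$ vanishes on a
fraction $c\ell^{\tau/8}$ of $B_{2t}(x)$. The Poincar\'e inequality gives
$$\int_{B_{2t}(x)}f^2\le C\ell^{-\tau/8}t^2\int_{B_{2t}(x)}|Xf|^2.$$
By Lemma \ref{smooth}, $|Xu-\xi|\le|\xi|/24$ in some ball $B_{c_1t}(x)$. Where $|Xu-\xi|\le|\xi|/12$, the functions $g$ and $W$ are comparable to their values at $x$. Hence
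$$t^{-2}\int_{B_{c_1t}(x)}W\chi^2\le C\ell^{-\tau/8}\int_{B_{2t}(x)\cap\{g>0\}}W\big(|X\chi|^2+g^{-2}|XXu|^2\chi^2\big).$$
For fixed $t$, sum over a maximal $c_1t$-separated set of such points $x$; the balls $B_{2t}(x)$ have bounded overlap.
By \eqref{rho} only $O(|\log\ell|)$ values of $t$ occur. With \eqref{o2} we obtain
$$\int_{\Omega_3}W\Theta\chi^2\le C\ell^{\tau/8}|\log\ell|\,(I+D).$$
For small $\ell$, \eqref{e4.1} and \eqref{o2} now give $I\le CD+C\lambda^{\gamma-p+2}\ell^{-2}\int g^{p-2}\chi^2$.
It remains to note that $W\le g^{p-2}$ everywhere, and that $W\ge c\lambda^{\gamma-p+2}g^{p-2}$ where $g>\lambda$.
\end{proof}

\section{Upper bounds for integrals near the critical set}

For $u$ $p$-harmonic in $B_4$, $E\subset B_3$ and $0<r\le1$, set
$$M_q(u,r;E)=\int_{E\cap\{\rho\le r\}}\Big(\frac{g_r}r\Big)^q.$$
Regularity of a ball is defined by a strict inequality. So if $Xu_i\to Xu$ locally uniformly in $B_4$, then
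$\limsup_i1_{\{\rho_i\le r\}}\le1_{\{\rho\le r\}}$ in $B_2$. Consequently $M_q(u,r;B_2)$, and the integral in \eqref{e5.1} below, are upper
semicontinuous in $u$. This section is devoted to the following two lemmas.

\begin{lem}\label{euclid}
Assume (i) of Theorem \ref{thm1}. There are $\ez_1>0$ and $C$ such that $M_{q+\ez_1}(v,r;B_2)\le Cr^{\ez_1}$ for all $r\in(0,1]$
and all $p$-harmonic $v$ in $B_8\subset\rr^m$ with $|Dv|\le8$.
\end{lem}

\begin{lem}\label{small}
There are $\ez_0>0$ and $C$ such that, if $u$ is $p$-harmonic in $B_4\subset\G$ with $g\le1$, and $r=2^{-k}$ with $k\ge0$, then
$$|\{x\in B_1:\rho(x)\le r,\ g_r(x)\ge r^2\}|\le Cr^{\ez_0}.$$
\end{lem}

We begin with an inequality between scales. For $L\ge4$ and $0\le a<1$, let $\mathcal S(L,a)$ be the class of $p$-harmonic functions in $B_L$ with
$g_t(0)\le t^a$ for $1\le t\le L$. Put
$$\Psi(r)=\sup_{u\in\mathcal S(L,a)}M_q(u,r;B_1),$$
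and note that $\Psi(r)\le Cr^{-q}$.

\begin{lem}\label{sub}
Let $u\in\mathcal S(L,a)$, $0<\theta\le\frac12$, $0<r\le1$ and $\Lambda(y)=\sup_{1\le t\le L}t^{-a}g_{t\theta}(y)$. Then
$$M_q(u,\theta r;B_1)\le\frac{\Psi(r)}{|B_1|}\int_{B_2\cap\{\rho\le2\theta\}}\Big(\frac{\Lambda(y)}\theta\Big)^q\,dy.$$
\end{lem}

\begin{proof}
Let $f=1_{\{\rho\le\theta r\}}(g_{\theta r}/(\theta r))^q$. By Fubini's theorem, $\int_{B_1}f\le\int_{B_2}\big(\avint_{B_\theta(y)}f\big)\,dy$.
The inner mean vanishes unless $\rho(y)\le2\theta$ and $\Lambda(y)>0$. In that case $x\mapsto u(y\delta_\theta x)/(\theta\Lambda(y))$ belongs to
$\mathcal S(L,a)$, so the mean is at most $(\Lambda(y)/\theta)^q\Psi(r)/|B_1|$.
\end{proof}

The next proof turns a qualitative statement into a uniform one by selecting finitely many scales. Ma, Wang and Zhu \cite{mwz} use this
device for H\"older exponents.

\begin{proof}[Proof of Lemma \ref{euclid}]
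We work in $\rr^m$ with the class $\mathcal S(4,0)$, so that $\Lambda=g_{4\theta}$. We claim that each $v$ in this class satisfies
\begin{equation}\label{e5.1}
\int_{B_2\cap\{\rho\le2\theta\}}(g_{4\theta}/\theta)^q\to0\quad\mbox{as }\theta\to0.
\end{equation}
Let $\theta<\frac1{18}$, $y\in B_2$ and $\rho(y)\le2\theta$. Let $\xi$ be the mean of $Dv$ on $B_{16\theta}(y)$, and $e$ the mean of $|Dv-\xi|$ there.
By \eqref{holder}, the scaled $C^{0,\alpha}$-norm of $Dv$ in $B_{8\theta}(y)$ is at most $C(|\xi|+e)$. If $e<c|\xi|$ with $c$ small, this forces
$|Dv-\xi|\le|\xi|/6$ in $B_{4\theta}(y)$, although that ball is not regular. Hence $|\xi|\le Ce$, and
$$g_{4\theta}(y)\le Ce\le C\theta\avint_{B_{16\theta}(y)}|D^2v|.$$
So the integral in \eqref{e5.1} is at most $C\int_{B_3\cap\{\rho\le18\theta\}}|D^2v|^q$. This tends to $0$ by (i), because $D^2v=0$ almost
everywhere on $\{Dv=0\}$.

The class is compact in $C^1_\loc(B_4)$ modulo constants. By upper semicontinuity there are $\theta_1,\dots,\theta_k<\frac1{18}$ such that, for each $v$,
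the integral in \eqref{e5.1} is less than $|B_1|/2$ for some $\theta=\theta_i$. Lemma \ref{sub} gives
$$\Psi(r)\le\frac12\max_i\Psi(r/\theta_i)\qquad\mbox{for }r\le\min_i\theta_i.$$
By iteration, $\Psi(r)\le Cr^{2\ez_1}$ for some $\ez_1>0$. As $g_r/r\le1/r$, we get $M_{q+\ez_1}(v,r;B_1)\le Cr^{\ez_1}$ in $\mathcal S(4,0)$.
The lemma follows by applying this to $v(2\,\cdot)/16$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{small}]
Let $x$ belong to the set in question and put $t_i=2^{-i}$. Since $g_1(x)\le4^kg_r(x)$, at least $k/2$ of the indices $i\in\{1,\dots,k\}$ satisfy
$g_{2t_i}(x)\le16g_{t_i}(x)$. For such $i$ choose $y\in B_{t_i}(x)$ with $g(y)\ge\frac12g_{t_i}(x)$. Then $g\le32g(y)$ in $B_{t_i}(y)$, and \eqref{holder}
gives $\rho(y)\ge2ct_i$ with $c<1$. Also $\rho\le3t_i$ in $B_{2t_i}(x)$. Thus $B_{ct_i}(y)$ lies in $A_i=B_2\cap\{ct_i\le\rho\le3t_i\}$, and
$$\mathcal N(x):=\sum_{i\ge1}\avint_{B_{2t_i}(x)}1_{A_i}\ge c_2k.$$
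The sets $A_i$ have bounded overlap. Let $\mathcal M$ be the maximal operator, $n\ge2$ a real number and $n'=\frac n{n-1}$. For $f\ge0$ supported in $B_1$,
$$\int\mathcal Nf\le\sum_i\int_{A_i}\mathcal Mf\le C\int_{B_2}\mathcal Mf\le C_2n\|f\|_{L^{n'}}.$$
So $\|\mathcal N\|_{L^n(B_1)}\le C_2n$. For large $k$ take $n=c_2k/(2C_2)$. Chebyshev's inequality bounds the measure of our set by $2^{-n}=r^{\ez_0}$.
\end{proof}

\section{Proofs of Theorem \ref{liou} and Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{liou}]
We may assume $s\ge2$. By Proposition \ref{c1a}, $H(1,1)$ holds. If $p\le4$, then $\kappa=2$ and Corollary \ref{liou0} applies.

Let $p>4$, so that we are in the setting of Section 4. By \eqref{scaled} it suffices to prove $H(2,1+a)$ for every $a<1$.
We know $H(2,1+\alpha)$. Fix $\bar a\in(\alpha,1)$, and assume $H(2,1+a)$ for some $a\in[\alpha,\bar a]$. We show, for $j=s,s-1,\dots,2$ in turn, that
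\begin{equation}\label{goal}
H(j,1+a+\ez^{(j)})\mbox{ holds for some $\ez^{(j)}\in(0,1)$ independent of $a$.}
\end{equation}
Finitely many applications of the case $j=2$ then give $H(2,1+\bar a)$.

Put $\theta=\frac{1+\bar a}2$ if $j=s$, and $\theta=\ez^{(j+1)}/6$ if $j<s$. Since $\gamma=p$ occurs only when $j=s=2$,
$$c_0:=\min\Big\{\frac{4\theta}p,\ 2\theta-\bar a(\gamma-p+2)\Big\}>0.$$
By Lemma \ref{basic}, Proposition \ref{c1a} and dilation, it is enough to consider $p$-harmonic $u$ in $B_4$ with $g\le1$.
Let $z\in\G_j$ with $r=\|z\|$ small, and let $w(x)=u(zx)-u(x)$. For a small $\ez<\min\{\alpha,\theta\}$ set
$$R=r^{1-\theta},\quad h=r^{1+a+\ez},\quad N=\lceil r^{-4\ez/(1-\bar a)}\rceil,\quad\ell=Nr^{1-\ez}\le R,\quad\lambda=\ell^{a-\ez}.$$

\emph{The level sets of $w$ are thin.} For $x\in B_{2R}$ we have $zx=xzz'$, where $z'=z^{-1}x^{-1}zx\in\G_{j+1}$ and $\|z'\|\le6R$.
If $j=s$, then $z'=0$; otherwise we use \eqref{goal} for $j+1$. In both cases
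$$\big|w(x)-[u(xz)-u(x)]\big|\le Cr^{1+a+3\theta}\le h/2\qquad(x\in B_{2R}).$$
Hence $|w|\le Cr^{1+a}$ in $B_{2R}$. By Lemma \ref{thin} (ii), for each $x\in B_R$ there is $i<N$ with $w(xz^i)\le Cr^{1+a+2\ez}+h/2\le h$.
We use \eqref{levels} and \eqref{level} with $J$ even and $S=Cr^{a+\theta}\le\lambda$.

\emph{A weighted Poincar\'e inequality.} Let $\omega=\max\{g,\lambda\}^{p-2}$, $\omega(E)=\int_E\omega$ and $\chi=\chi_{l+1}$.
The function $\omega^{1/2}\chi$ is Lipschitz by Lemma \ref{smooth} and \eqref{rho}. Lemma \ref{thin} (i), with $Nr=r^\ez\ell$, gives
$$\int\omega\chi^2\le Cr^{2\ez}\ell^2\Big[\int\omega|X\chi|^2+\int_{\{g>\lambda\}}g^{p-4}|XXu|^2\chi^2\Big].$$
Apply Lemma \ref{hardy} with $\tau=\ez$. Its last term contributes at most $Cr^{2\ez}\int\omega\chi^2$ and is absorbed. Thus
\begin{equation}\label{wp}
\int\omega\chi^2\le C\ell^2\Big[\lambda^{p-2}\int|X\chi|^2+\lambda^{p-2-\gamma}\int g^{p-2}|X\chi|^2\Big].
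\end{equation}

\emph{Iteration.} By \eqref{level} and $S\le\lambda$,
$$\int\big(g^{p-2}|X\chi|^2+|X\chi|^p\big)\le CS^2\omega(E_l).$$
As $|E_l|\le\lambda^{2-p}\omega(E_l)$, H\"older's inequality yields
$\lambda^{p-2}\int|X\chi|^2\le C\lambda^{2-4/p}S^{4/p}\omega(E_l)$. Since $\chi\ge h/J$ on $E_{l+2}$, we deduce from \eqref{wp} that
\begin{align*}
\omega(E_{l+2})&\le C\ell^2h^{-2}\big[\lambda^{2-4/p}S^{4/p}+\lambda^{p-2-\gamma}S^2\big]\omega(E_l)\\
&\le Cr^{-O(\ez)}\big[r^{4\theta/p}+r^{2\theta-a(\gamma-p+2)}\big]\omega(E_l)\le Cr^{c_0/2}\omega(E_l),
\end{align*}
for a small $\ez$ independent of $a$ and $J$. So $\omega(E_J)\le Cr^{c_0J/4}$.

If $w(0)>3h$, then $B_{h/2}\subset E_J$ because $|Xw|\le2$, and $\omega(E_J)\ge c\lambda^{p-2}h^Q\ge cr^{p+3Q}$.
With $J>4(p+3Q)/c_0$ this is impossible for small $r$. Hence $u(z)-u(0)\le3h$, and likewise for $-u$.
This proves \eqref{goal} with $\ez^{(j)}=\ez$.
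\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Clearly (iii) implies (ii). Since $XX(v\circ\pi)=(D^2v)\circ\pi$, (ii) implies (i).
Assume (i), and let $q_2=q+\ez_1$ with $\ez_1$ from Lemma \ref{euclid}. We first claim that for each $a\in(0,1)$ there are $L$ and $C$ such that
\begin{equation}\label{almost}
M_{q_2}(u,r;B_1)\le Cr^{-2(1-a)q_2}\qquad\forall u\in\mathcal S(L,a),\ 0<r\le1.
\end{equation}

Let $\theta=2^{-k}$, $k\ge1$, and $\mathcal T=\{2\theta,4\theta,\dots,1\}$. If $L_i\to\infty$ and $u_i\in\mathcal S(L_i,a)$, then by \eqref{holder} a subsequence of
$u_i-u_i(0)$ converges locally uniformly, together with the horizontal gradients, to a $p$-harmonic function in $\G$ of growth $1+a$.
By Theorem \ref{liou} the limit is $v\circ\pi$, and $|Dv|\le8$ in $B_8$. The functions $\rho$ and $g_t$ of $v\circ\pi$ are the lifts of those of $v$, so
$$M_{q_2}(v\circ\pi,t;B_2)\le CM_{q_2}(v,t;B_2)\le Ct^{\ez_1}.$$
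By upper semicontinuity there is therefore $L=L(a,\theta)$ such that
$$M_{q_2}(u,t;B_2)\le C_0t^{\ez_1}\qquad\forall u\in\mathcal S(L,a),\ t\in\mathcal T,$$
where $C_0$ is independent of $a$ and $\theta$.

For $y\in B_2$ and $1\le t\le L\theta$ we have $g_t(y)\le(t+2)^a\le3t^a$. So the function $\Lambda$ of Lemma \ref{sub} satisfies
$\Lambda(y)\le3\theta^a\big(1+\max_{t\in\mathcal T}t^{-a}g_t(y)\big)$. That lemma, with exponent $q_2$, gives
$$\Psi(\theta r)\le C\theta^{-(1-a)q_2}\Big[1+\sum_{t\in\mathcal T}t^{(1-a)q_2}C_0t^{\ez_1}\Big]\Psi(r)\le C_1\theta^{-(1-a)q_2}\Psi(r),$$
with $C_1$ independent of $\theta$ and $L$. Choose $\theta$ with $C_1\le\theta^{-(1-a)q_2}$ and iterate to get \eqref{almost}.

Now fix $q_1\in(q,q_2)$, and choose $a$ so close to $1$ that
$$\ez_2:=\ez_0\Big(1-\frac{q_1}{q_2}\Big)-2(1-a)q_1>0.$$
Let $u$ be $p$-harmonic in $B_L$ with $g\le1$, and let $r=2^{-k}$. We treat the sets $\{g_r<r^2\}$ and $\{g_r\ge r^2\}$ separately.
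H\"older's inequality, \eqref{almost} and Lemma \ref{small} give
$$M_{q_1}(u,r;B_1)\le Cr^{q_1}+Cr^{\ez_2}.$$
By Lemma \ref{smooth}, $|XXu|\le Cg_r/r$ where $r/2<\rho\le r$. Hence
\begin{equation}\label{sum}
\int_{B_1\cap\{g>0\}}|XXu|^{q_1}\le C\sum_{k\ge0}M_{q_1}(u,2^{-k};B_1)\le C.
\end{equation}
The locally Lipschitz fields $(1-\ez/g)_+Xu$ converge uniformly to $Xu$ as $\ez\to0$, and their horizontal derivatives are bounded by
$C|XXu|1_{\{g>0\}}$. So the distributional derivative $XXu$ lies in $L^{q_1}(B_1)$, with norm bounded by \eqref{sum}.
Finally, \eqref{main} follows by rescaling, covering $B_r(x)$ with balls of radius $r/(4L)$, and using \eqref{holder}.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor1} and \ref{cor2}]
If $m\le4$, then \eqref{range} holds for all $p$. If $m\ge4$ and $p<3+\frac2{m-2}$, it holds because $p<4$.
So it suffices to decide (i) of Theorem \ref{thm1}.

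By \cite{im}, planar $p$-harmonic functions are of class $C^2$ when $p\le2$. When $p>2$ they belong to $W^{3,t}_\loc$ for
$1\le t<\frac2{2-\alpha_p}$, hence to $W^{2,q}_\loc$ for $q<q_p$. For $p>2$ there is also a nonzero planar $p$-harmonic function that is homogeneous of
degree $1+\alpha_p$; see \cite{im}. Its Hessian is homogeneous of degree $\alpha_p-1$ and is not in $L^{q_p}_\loc$. This proves Corollary \ref{cor1}.
Under the assumptions of Corollary \ref{cor2}, (i) holds with $q=2$ by \cite{mw}, and (iii) gives the conclusion.
\end{proof}

\end{document}
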